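# A short proof of Vinogradov's mean value theorem in $\mathbb Z[t]$ modulo $t^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wooley recently proved an essentially sharp mean value theorem for polynomial systems over $\mathbb Z[t]/(t^2)$ with non-vanishing Wronskian, using nested efficient congruencing. We give a short, self-contained proof with no induction on the degree and no bootstrapping of exponents. We split the exponential sum according to the sizes of its subsums over residue classes, and then use only $L^2$ orthogonality and pointwise bounds. The classical Vinogradov mean value theorem is not assumed, and follows as a corollary.

## 1. Introduction

Let $R=\mathbb Z[t]/(t^2)$. Given $\varphi_1,\dots,\varphi_k\in\mathbb Z[t,u]$, regard $\varphi=(\varphi_1,\dots,\varphi_k)$ as a polynomial map $R\to R^k$. Let $W_0\in\mathbb Z[u]$ be the reduction modulo $t$ of the Wronskian $\det(\varphi_j^{(i)}(u))_{1\le i,j\le k}$. Write $\Upsilon_{s,k}(X;\varphi)$ for the number of solutions of
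$$\varphi(x_1)+\dots+\varphi(x_s)=\varphi(x_{s+1})+\dots+\varphi(x_{2s})$$
with all $x_i$ in the box $\mathcal B=\{u+vt\in R: |u|,|v|\le X\}$.

**Theorem 1.** *Suppose that $W_0\ne0$ and $1\le s\le k(k+1)/2$. Then $\Upsilon_{s,k}(X;\varphi)\ll X^{2s+\varepsilon}$ for every $\varepsilon>0$. More precisely, there is $C=C(k)$ such that, for all $X$ sufficiently large in terms of $\varphi$,*
$$\Upsilon_{s,k}(X;\varphi)\le X^{2s+C/\log\log X}.$$

### Previous work

The bound $X^{2s+\varepsilon}$ is the main theorem of Wooley [12, Theorem 1.1]. His proof occupies §§2–10 of that paper and refers to [11] for much of the iteration. The case $\varphi_j=u^j$ also follows from the decoupling theorem of Guo and Zorin-Kranich [6], which improved on Parsell, Prendiville and Wooley [8]. I know of no other proof.

Theorem 1 contains the main conjecture in Vinogradov's mean value theorem. Indeed, take $\varphi_j=u^j$ and $s=k(k+1)/2$. By the pigeonhole principle, each solution $\mathbf u$ of the classical system extends to $\gg X^s$ solutions $(\mathbf u,\mathbf v)$. That conjecture was proved by Wooley [10] for $k=3$, and in general by Bourgain, Demeter and Guth [1] and by Wooley [11]. The shortest proof I know is that of Guo, Li, Yung and Zorin-Kranich [5]. The proofs in [1, 5, 6, 11, 12] all use the theorem in lower degrees, and all bootstrap an unknown optimal exponent through a system of Hölder inequalities.

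### What is new

The contribution is the proof, which also gives the explicit exponent in Theorem 1. It needs no lower-degree theorem, no extremal exponent and no iteration of mixed mean values. The conditioning argument of [12, §6] is replaced by the triangle inequality, and the congruence theorem of [12, §3] is bypassed. Beyond elementary algebra and Fourier analysis, the only input is Bertrand's postulate.

Here is the idea. We split the exponential sum into a few pieces. In each piece, the subsums over classes modulo $p^c$ obey a pointwise bound, recorded by a number $H_c$, and have total $L^2$ mass $M_c$. With $s=k(k+1)/2$, it suffices to show that $H_c^{s-1}M_c$ is almost increasing in $c$. When $H_c\ll H_{c+1}$, this follows from $M_c\le M_{c+1}$. Otherwise $k$ well separated subclasses must contribute, and orthogonality gives
$$M_c\le p^{6k}M_{c+b}\prod_{j=2}^k\frac{H_{c+jb}}{H_c}.$$
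Since $2+\dots+k=s-1$, this is exactly what is needed if $(H_c)$ is a geometric progression and $b$ is large. A suitable choice of $b$ handles every other sequence.

### Sources of ideas

Sorting by amplitude at every scale comes from Guth's approach to decoupling for the parabola (see [3]) and from the pruning of Guth, Maldague and Wang [7]. Guo, Li and Yung [4] used the fact that $p$-adic pruning preserves Fourier support exactly. The selection of $k$ separated subclasses is the broad–narrow argument of Bourgain and Guth [2]. Removing one factor at each of the depths $2b,\dots,kb$ is modelled on Wooley's multigrade efficient congruencing [9]. There the factors are removed by Hölder's inequality, and here by a pointwise bound. The use of a prime not dividing the Wronskian, and the normal form (4.2), follow [11, 12].

## 2. Reduction to one prime

Let $G\cong(\mathbb R/\mathbb Z)^{2k}$ be the group of additive characters of $R^k$. All integrals and norms are taken with respect to Haar probability measure on $G$. For finite $\mathcal A\subset R$ put
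$$f_{\mathcal A}(\chi)=\sum_{x\in\mathcal A}\chi(\varphi(x))\qquad(\chi\in G).$$
By orthogonality, $\Upsilon_{s,k}(X;\varphi)=\|f_{\mathcal B}\|_{2s}^{2s}$. The norm $\|f_{\mathcal B}\|_{2s}$ is non-decreasing in $s$, so from now on we take
$$s=k(k+1)/2.$$

**Proposition 2.** *Let $N\ge4$ be an integer, and put $B=Nk^{4N}$ and $n=NB$. Let $p$ be a prime with*
$$p^{1/N}\ge\max\{(2k)^{2s},\ 1+\log_2p\}.\tag{2.1}$$
*Suppose that the elements of $\mathcal A\subset R$ are distinct modulo $p^n$, and that $p\nmid W_0(u)$ whenever $u+vt\in\mathcal A$. Then*
$$\|f_{\mathcal A}\|_{2s}\le p^{n(1+8/N)}.$$

*Proof of Theorem 1, assuming Proposition 2.* Let $X$ be large and take
$$N=\left\lfloor\frac{\log\log X}{20\log(2k)}\right\rfloor,\qquad\text{so that}\qquad n\le(2k)^{4N}\le(\log X)^{1/5}.$$
Put $g=1+\deg W_0$ and $Y=(3X)^{1/n}$. By Bertrand's postulate we can choose $gn$ distinct primes in $(Y,2^{gn}Y]$. Each has $\log p\ge(\log X)^{4/5}$ and so satisfies (2.1). Each also satisfies
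$$3X<p^n\le 3X\cdot2^{gn^2}\le X^{1+1/N}.$$

The product of these primes exceeds $X^g$, while $|W_0(u)|<X^g$ for $|u|\le X$. So if $W_0(u)\ne0$, one of them does not divide $W_0(u)$. Hence $\mathcal B$ splits into at most $gn$ sets to which Proposition 2 applies, together with at most $g(2X+1)$ points at which $W_0(u)=0$. Therefore
$$\|f_{\mathcal B}\|_{2s}\le g(2X+1)+gnX^{(1+1/N)(1+8/N)}\le X^{1+12/N}.\qquad\square$$

Sections 3–6 prove Proposition 2. Note that (2.1) implies $p>4k$.

## 3. Splitting by size

A *class of level $c$* is a coset $I$ of $p^cR$. Its *children* are the $p^2$ classes of level $c+1$ that it contains. Its *strips* are the $p$ cosets of the ideal $(p^{c+1},p^ct)$ that it contains. Each strip is a union of $p$ children.

Let
$$\Lambda=\{2k\cdot2^i: i\in\mathbb Z,\ 0\le i\le\log_2p\}.$$
Then $p\le\max\Lambda\le p^2$ and $|\Lambda|\le p^{1/N}$. Given a sequence $\lambda=(\lambda_2,\dots,\lambda_{n-1})$ in $\Lambda$, put
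$$A_n=1,\qquad A_c=\lambda_c\,pA_{c+1}\quad(2\le c<n).$$

We define functions $F_I$ on $G$, with $|F_I|\le A_c$ for $I$ of level $c$, by downward induction on $c$. At level $n$ let $F_I=f_{\mathcal A\cap I}$, a sum with at most one term. For $I$ of level $c$ with $2\le c<n$, let $T_I$ be the sum of $F_J$ over the children $J$ of $I$. Since $|T_I|\le p^2A_{c+1}$, for each $\chi$ there is a least $\mu\in\Lambda$ with $|T_I(\chi)|\le\mu\,pA_{c+1}$. Set
$$F_I(\chi)=\begin{cases}T_I(\chi)&\text{if this least $\mu$ equals }\lambda_c,\\0&\text{otherwise.}\end{cases}$$

The function $T_I$ depends only on $\lambda_{c+1},\dots,\lambda_{n-1}$, and summing $F_I$ over $\lambda_c\in\Lambda$ gives back $T_I$. By induction, summing $F_I$ over $\lambda_c,\dots,\lambda_{n-1}$ gives $f_{\mathcal A\cap I}$. Thus
$$f_{\mathcal A}=\sum_\lambda\ \sum_{I\text{ of level }2}F_I.\tag{3.1}$$

From now on fix $\lambda$. For $I$ of level $c$, the construction has three properties, the first two for $c<n$.

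* **(a)** $|F_I|\le|T_I|$.
* **(b)** If $\lambda_c>2k$, then $|F_I|>A_c/2$ wherever $F_I\ne0$.
* **(c)** If $\psi\in G$ and $\psi\circ\varphi$ takes a constant value $\zeta$ on $I$, then $F_I(\chi\psi)=\zeta F_I(\chi)$ for all $\chi\in G$.

Properties (a) and (b) are immediate. Property (c) is clear at level $n$. It passes from the children of $I$ to their sum $T_I$. It then passes to $F_I$, because $|\zeta|=1$ and the cutoff depends only on $|T_I|$.

Finally, put
$$H_c=(p^cA_c)^2,\qquad M_c=\sum_{I\text{ of level }c}\int|F_I|^2.$$
Then
$$1\le H_c/H_{c+1}=\lambda_c^2\le p^4,\qquad H_n=p^{2n},\qquad M_n=|\mathcal A|\le p^{2n}.\tag{3.2}$$

## 4. Orthogonality

The following lemma is the only place where the Wronskian is used in proving Proposition 2.

**Lemma 3.** *Let $I$ be a class of level $c\ge1$, and let $d\ge0$. Let $K_0,\dots,K_d$ be classes contained in distinct strips of $I$, where $K_i$ has level $c+l_i\le n$ and $l_i\ge1$. Suppose that $c+l_0<n$ and*
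$$\sum_{i=1}^d\lfloor l_0/l_i\rfloor\le k-1.\tag{4.1}$$
*Then, with $w=|F_{K_1}\cdots F_{K_d}|^2$,*
$$\int|F_{K_0}|^2w\le\sum_{J\text{ a child of }K_0}\int|F_J|^2w.$$

*Proof.* If $I\cap\mathcal A$ is empty then both sides vanish, so fix $\xi\in I\cap\mathcal A$. By (a), it suffices to show that $\int F_J\overline{F_{J'}}\,w=0$ for distinct children $J,J'$ of $K_0$.

We shall find $\psi\in G$ such that $\psi\circ\varphi$ is constant on each of $J,J',K_1,\dots,K_d$, with different values on $J$ and $J'$. By (c), the measure-preserving substitution $\chi\mapsto\chi\psi$ then multiplies the integral by a number other than $1$, so the integral vanishes.

Work in the local ring $R_p=\mathbb Z_p[t]/(t^2)$, with maximal ideal $\mathfrak m=(p,t)$ and residue field $\mathbb F_p$. The matrix $D$ with columns $\varphi^{(j)}(\xi)/j!$, for $1\le j\le k$, is invertible over $R_p$ by the hypothesis on $W_0$. Taylor's formula gives
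$$D^{-1}\bigl(\varphi(\xi+z)-\varphi(\xi)\bigr)\equiv(z,z^2,\dots,z^k)\pmod{z^{k+1}}.$$
Put $z=p^cy$ and multiply the $j$th coordinate by $p^{(k-j)c}$. Since $c\ge1$, we obtain linear forms $L_j$ on $R_p^k$ and polynomials $P_j\in R_p[y]$ with
$$L_j\bigl(\varphi(\xi+p^cy)-\varphi(\xi)\bigr)=p^{kc}P_j(y),\qquad P_j(y)\equiv y^j\pmod p.\tag{4.2}$$

Write $K_i=\xi+p^c(y_i+p^{l_i}R)$. The $y_i$ are distinct modulo $\mathfrak m$, because the $K_i$ lie in distinct strips. Put $r_i=\lfloor l_0/l_i\rfloor$ for $i\ge1$, and $r_0=k-r_1-\dots-r_d$. By (4.1), $r_0\ge1$.

For $P=\sum_ja_jP_j$ with $a_j\in R_p$, the $k$ values
$$P^{(m)}(y_i)\qquad(0\le i\le d,\ 1\le m\le r_i)$$
can be prescribed arbitrarily. Indeed, this is a square linear system in the $a_j$. Modulo $\mathfrak m$, the homogeneous system says that $\sum_jja_jy^{j-1}\in\mathbb F_p[y]$ has $k$ zeros counted with multiplicity. As $p>k$, this forces every $a_j$ to vanish in $\mathbb F_p$. So the determinant of the system is a unit.

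Prescribe $P'(y_0)=1$, and let the other $k-1$ values be $0$. We have $2l_0>l_0$, and $(r_i+1)l_i>l_0$ for $i\ge1$. Hence Taylor's formula gives, for all $z\in R_p$,
$$\begin{aligned}P(y_0+p^{l_0}z)&\equiv P(y_0)+p^{l_0}z&&\pmod{p^{l_0+1}},\\ P(y_i+p^{l_i}z)&\equiv P(y_i)&&\pmod{p^{l_0+1}}\qquad(1\le i\le d).\end{aligned}$$

Let $L=\sum_ja_jL_j$, regarded as a homomorphism from $R^k$ to the finite group $R_p/p^{kc+l_0+1}R_p$. By (4.2), $L\circ\varphi$ is constant on each of $K_1,\dots,K_d$ and on each child of $K_0$, and it takes distinct values on distinct children. Take $\psi$ to be $L$ followed by a character that separates the values on $J$ and $J'$. $\square$

The case $d=0$, $l_0=1$ gives
$$M_c\le M_{c+1}\qquad(2\le c<n).\tag{4.3}$$

## 5. The main inequality

**Lemma 4.** *Suppose that $c\ge2$, $b\ge1$, $c+kb\le n$ and $\lambda_c>2k$. Then*
$$M_c\le p^{6k}M_{c+b}\prod_{j=2}^k\frac{H_{c+jb}}{H_c}.$$

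*Proof.* Let $I$ have level $c$, and consider a point of $G$ at which $F_I\ne0$. Call a child $J$ of $I$ *large* if $|F_J|\ge p^{-3}A_c$ at this point. The other children contribute at most $A_c/p\le A_c/4$ to $|T_I|$. If the large children met fewer than $k$ strips, they would contribute at most
$$kpA_{c+1}=kA_c/\lambda_c\le A_c/4,$$
since $\lambda_c\ge4k$. This would contradict (b). So there are large children in $k$ distinct strips. As $|F_I|\le A_c$, it follows that everywhere on $G$
$$A_c^{2k-2}|F_I|^2\le p^{6k}\sum_{(I_1,\dots,I_k)}|F_{I_1}\cdots F_{I_k}|^2,\tag{5.1}$$
where the sum is over $k$-tuples of children of $I$ lying in distinct strips.

Fix such a tuple. For $1\le l\le kb$ put
$$S_i(l)=\sum_{\substack{K\subset I_i\\K\text{ of level }c+l}}|F_K|^2,$$
and call $l$ the *depth* of $S_i(l)$. Then
$$S_i(1)=|F_{I_i}|^2,\qquad S_i(l)\le p^{2(l-1)}A_{c+l}^2.\tag{5.2}$$
Consider the integral of a product of such factors, with distinct indices $i$. Applying Lemma 3 term by term gives the following rule.

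> Raising the depth of one factor from $l$ to $l+1$ does not decrease the integral, provided that the depths $l'$ of the other factors satisfy $\sum\lfloor l/l'\rfloor\le k-1$.

We apply the rule to $\int S_1(1)\cdots S_k(1)$ in $k$ stages.

*Stage 1.* Raise all $k$ depths to $b$, one step at a time, always choosing a factor of least depth. Each of the other $k-1$ factors contributes at most $1$ to the sum in the rule, so every step is allowed.

*Stage $j$, for $j=2,\dots,k$.* At the start of this stage the integrand is
$$S_1(b)\prod_{i=j}^kS_i((j-1)b).$$
Leave $S_1(b)$ alone, and raise the depths of $S_j,\dots,S_k$ to $jb$, always choosing one of least depth among them. The chosen depth $l$ is less than $jb$, so $S_1(b)$ contributes $\lfloor l/b\rfloor\le j-1$. The other $k-j$ factors contribute at most $1$ each. The total is at most $k-1$, so every step is allowed. Now remove the factor $S_j(jb)$ using the pointwise bound (5.2).

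After stage $k$ only $S_1(b)$ remains, and we have shown that
$$\int|F_{I_1}\cdots F_{I_k}|^2\le\Bigl(\prod_{j=2}^kp^{2(jb-1)}A_{c+jb}^2\Bigr)\int S_1(b).$$
Sum this over the at most $p^{2(k-1)}$ choices of $I_2,\dots,I_k$, and then over $I_1$ and $I$. By (5.1),
$$A_c^{2k-2}M_c\le p^{6k}M_{c+b}\prod_{j=2}^kp^{2jb}A_{c+jb}^2.$$
This is the claim, since $p^{2jb}A_{c+jb}^2/A_c^2=H_{c+jb}/H_c$. $\square$

## 6. Proof of Proposition 2

Put $Q_c=H_c^{s-1}M_c$. We claim that for each $c$ with $2\le c\le n-B$, there is an integer $b$ with $1\le b\le B$ and
$$Q_c\le p^{7sb/N}Q_{c+b}.\tag{6.1}$$

If $\lambda_c=2k$, take $b=1$. By (3.2), (4.3) and (2.1),
$$Q_c\le(2k)^{2s-2}Q_{c+1}\le p^{1/N}Q_{c+1}.$$

If $\lambda_c>2k$, define $\theta(b)$ for $1\le b\le B$ by
$$H_c/H_{c+b}=p^{b\theta(b)}.$$
By (3.2), $0\le\theta(b)\le4$. Start with $b=N$. Whenever some $j\in\{2,\dots,k\}$ has $\theta(jb)<\theta(b)-1/N$, replace $b$ by $jb$. There can be at most $4N-1$ replacements, so $kb\le Nk^{4N}=B$ throughout. We stop at some $b\ge N$ with
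$$\theta(jb)\ge\theta(b)-1/N\qquad(2\le j\le k).$$
Since $2+\dots+k=s-1$, this gives
$$\prod_{j=2}^k\frac{H_{c+jb}}{H_c}\le p^{-(s-1)b(\theta(b)-1/N)}=p^{(s-1)b/N}\Bigl(\frac{H_{c+b}}{H_c}\Bigr)^{s-1}.$$
Lemma 4 now yields $Q_c\le p^{6k+(s-1)b/N}Q_{c+b}$. This implies (6.1), because $k\le s$ and $b\ge N$.

Starting at $c=2$, apply (6.1) until we reach a level $c$ with $n-B<c\le n$. Then use (3.2) and (4.3) to pass to level $n$. As $B=n/N$, we obtain
$$Q_2\le p^{7sn/N}p^{4sB}Q_n\le p^{2sn+11sn/N}.$$
For each class $I$ of level $2$ we have
$$\int|F_I|^{2s}\le A_2^{2s-2}M_2\le Q_2,$$
so $\|F_I\|_{2s}\le p^{n+6n/N}$. This holds for every $\lambda$. The sum (3.1) has at most $p^4|\Lambda|^n\le p^{2n/N}$ terms, so the triangle inequality gives
$$\|f_{\mathcal A}\|_{2s}\le p^{n+8n/N}.$$
This proves Proposition 2, and with it Theorem 1. $\square$

## 7. Number fields and function fields

The same proof gives the extensions outlined in [12, Theorems 11.1 and 12.1]. Replace $\mathbb Z$ by a ring $\mathcal O$, which is either the ring of integers of a number field or $\mathbb F_q[T]$ of characteristic greater than $k$. Let $u$ and $v$ range over a set of size $Z$. In the first case this is a cube centred at $0$ with respect to a fixed integral basis. In the second it is the set of polynomials up to a given degree. The number of solutions is then $O(Z^{2s+\varepsilon})$.

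To see this, let $G$ be the compact dual of $(\mathcal O[t]/(t^2))^k$, and use a prime ideal $\mathfrak p$ of residue characteristic greater than $k$. In congruences, and in the proof of Lemma 3, read $p$ as a uniformiser of the completion $\mathcal O_{\mathfrak p}$, and $\mathbb F_p$ as $\mathcal O/\mathfrak p$. In counts and inequalities, read $p$ as $|\mathcal O/\mathfrak p|$. Sections 3–6 are then unchanged.

For the reduction in Section 2, fix $N$ and let $Z$ be large. Non-zero differences of admissible values of $u$ or $v$ have norm $O(Z)$, and non-zero values of $W_0(u)$ have norm $O(Z^{g-1})$. Choose $gn$ prime ideals with norms between $C_1Z^{1/n}$ and $C_2Z^{1/n}$, for suitable large constants $C_1<C_2$. They exist by the prime ideal theorem, or by the count of irreducible polynomials of a given degree. In the number field case their residue characteristics exceed $k$ once $Z$ is large. The same partition gives $\|f_{\mathcal B}\|_{2s}\ll_N Z^{1+8/N}$, and $N$ is arbitrary.

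## References

1. J. Bourgain, C. Demeter and L. Guth, *Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three*, Ann. of Math. 184 (2016), 633–682.
2. J. Bourgain and L. Guth, *Bounds on oscillatory integral operators based on multilinear estimates*, Geom. Funct. Anal. 21 (2011), 1239–1295.
3. C. Demeter, *Fourier Restriction, Decoupling, and Applications*, Cambridge University Press, 2020.
4. S. Guo, Z. K. Li and P.-L. Yung, *Improved discrete restriction for the parabola*, arXiv:2103.09795.
5. S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, *A short proof of $\ell^2$ decoupling for the moment curve*, Amer. J. Math. 143 (2021); arXiv:1912.09798.
6. S. Guo and P. Zorin-Kranich, *Decoupling for moment manifolds associated to Arkhipov–Chubarikov–Karatsuba systems*, Adv. Math. 360 (2020); arXiv:1811.02207.
7. L. Guth, D. Maldague and H. Wang, *Improved decoupling for the parabola*, arXiv:2009.07953.
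8. S. T. Parsell, S. M. Prendiville and T. D. Wooley, *Near-optimal mean value estimates for multidimensional Weyl sums*, Geom. Funct. Anal. 23 (2013), 1962–2024.
9. T. D. Wooley, *Multigrade efficient congruencing and Vinogradov's mean value theorem*, Proc. London Math. Soc. 111 (2015), 519–560.
10. T. D. Wooley, *The cubic case of the main conjecture in Vinogradov's mean value theorem*, Adv. Math. 294 (2016), 532–561.
11. T. D. Wooley, *Nested efficient congruencing and relatives of Vinogradov's mean value theorem*, Proc. London Math. Soc. 118 (2019), 942–1016.
12. T. D. Wooley, *Efficient congruencing in $\mathbb Z[t]$ modulo $t^2$*, arXiv:2611.03487 (2026).
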